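\documentclass[11pt,a4paper]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{The strong ratio limit property can fail on periodic hyperbolic manifolds and on Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
We show that every closed Riemannian manifold with large fundamental group has a one-ended covering, with cocompact deck group, on which Davies' strong ratio limit conjecture is false. This gives counterexamples of constant curvature \(-1\) in every dimension at least two, and it determines which closed manifolds of dimension two or three have such a covering. We begin with a tree of lattices, coloured alternately, on which approximate ground states can concentrate on either colour. Attaching an amenable group to one colour and a nonamenable group to the other forces the diagonal of the heat kernel onto the first colour, with a bound independent of the groups. The two roles are then exchanged infinitely often by changing long relations. The same method gives a Cayley graph whose lazy simple random walk has no ratio limit.

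\section{Introduction and main results}

A complete connected Riemannian manifold with heat kernel \(p_t\) has the \emph{strong ratio limit property} if
\[
 \lim_{t\to\infty}\frac{p_t(x,y)}{p_t(o,o)}
\]
exists in \((0,\infty)\) for all points \(x,y,o\). Davies \cite[Section~5]{Davies} conjectured that this always holds. One pair of points for which \(p_t(x,x)/p_t(y,y)\) has no limit rules the property out.

The property is known under nonnegative Ricci curvature, as a consequence of \cite{LiYau}, and for critical self-adjoint operators \cite{Pinchover}. Other positive results use a cocompact group of symmetries. Ledrappier and Lim \cite{LL} established it on the universal cover of any closed negatively curved manifold. For symmetric, finitely supported, aperiodic random walks, it holds on amenable groups by Avez \cite{Avez} and on hyperbolic groups by Gou\"ezel \cite{Gouezel}. Whether it holds for random walks on all groups is recorded as unknown in \cite[Section~1]{DDG} and \cite[Section~3]{DGP}.

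Kozma \cite{Kozma} found a graph without the property and sketched a version for manifolds. Li \cite{Li} constructed a two-ended warped cylinder of bounded curvature on which a diagonal quotient has lower limit at most \(1/2\) and upper limit at least \(2\). Its product with a line is a one-ended example in dimension three. These examples are inhomogeneous: their geometry keeps changing with the distance from a base point. We show that the failure also occurs with constant curvature, one end and a cocompact isometry group, already for surfaces.

Call a connected Riemannian covering \(M\to X\) of a closed manifold \emph{periodic} if it is a normal covering of some finite covering of \(X\). A group is \emph{large} if a subgroup of finite index maps onto the free group \(\F_2\).

\begin{theorem}\label{thm:main}
Let \(X\) be a closed connected Riemannian manifold with large fundamental group, for instance any closed hyperbolic surface, and let \(R>1\). There are a periodic covering \(M\to X\) with one topological end and points \(x,y\in M\) in the same fibre such that
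\begin{equation}\label{eq:target}
 \liminf_{t\to\infty}\frac{p_t(x,x)}{p_t(y,y)}\le\frac1R<R\le
 \limsup_{t\to\infty}\frac{p_t(x,x)}{p_t(y,y)}.
\end{equation}
\end{theorem}

In particular, the theorem of Ledrappier and Lim does not extend from universal coverings to normal coverings. The Harnack inequality keeps the quotient between positive constants for \(t\ge1\), so \(R=\infty\) is impossible. Corollary~\ref{cor:hyp} gives hyperbolic examples in all dimensions, and Corollary~\ref{cor:low} shows that largeness is necessary in dimensions two and three. There is also a discrete version, which answers the question for groups.

\begin{theorem}\label{thm:cayley}
For every \(\varepsilon>0\) there are a group \(G\), a finite symmetric generating set \(S\) and an element \(g\in S\) such that lazy simple random walk on the Cayley graph satisfies
\[
 \liminf_{n\to\infty}\frac{P^n(e,g)}{P^n(e,e)}\le\varepsilon,
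 \qquad
 \limsup_{n\to\infty}\frac{P^n(e,g)}{P^n(e,e)}\ge1-\varepsilon .
\]
\end{theorem}

The construction starts from copies of \(\Z^6\), joined along a tree by long paths and coloured alternately. The bottom of the spectrum can be approached by functions that live almost entirely on one colour. A nonamenable covering over the other colour acts there like a positive potential. Its strength enters our upper and lower spectral estimates linearly and cancels, so an arbitrarily weak potential decides which colour dominates. We do not claim that the resulting deck groups are finitely presented, and we do not settle the conjecture for universal covers of closed manifolds.

Alternating dominance is Kozma's idea, and the scheme of a fixed model followed by fixed-time stability is taken from Li. Concentration on one lattice is a continuous form of the degeneracy that Cartwright \cite{Cartwright} found on \(\Z^d*\Z^d\) for \(d\ge5\). Candellero and Gilch \cite{CG} studied the associated transition between the free factors. Lifting test functions to coverings is a standard method \cite{Brooks,BMP}. Our groups use widely spaced lamps and diagonal products, as in \cite{NN,BZ}.

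Section~\ref{sec:covers} sets up the coverings. The model comparison occupies Section~\ref{sec:model} and the stability statements occupy Section~\ref{sec:stability}. Theorem~\ref{thm:main} and its corollaries are proved in Section~\ref{sec:construction}, and Theorem~\ref{thm:cayley} in Section~\ref{sec:cayley}.

\section{The tiled coverings and their heat kernels}\label{sec:covers}

\subsection{Tiles and labelled graphs}

Since \(\F_{10}\) has finite index in \(\F_2\), we may replace \(X\) by a finite covering and assume that \(\pi_1(X)\) maps onto \(\F_{10}\). Realize this homomorphism by a map to a bouquet of ten circles, transverse to one interior point of each circle. The preimage of these points is a finite disjoint union of closed connected two-sided hypersurfaces. The homomorphism factors through the fundamental group of their dual graph, which therefore has rank at least ten. Ten edges outside a spanning tree give hypersurfaces \(\Sigma_1,\dots,\Sigma_{10}\) with connected complement. Cutting along them produces a compact connected \emph{tile} \(T\) with boundary components \(\Sigma_j^\pm\). We rescale the metric so that \(\vol T=1\). Unless stated otherwise, the positive constants \(c,C,C_0,C_1,C_2\) depend only on \(X\) and these hypersurfaces.

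A \emph{labelled graph} is a countable set \(V\) with permutations \(s_1,\dots,s_{10}\), where \(v\) is adjacent to each \(s_j^{\pm1}v\). Take a tile \(T_v\) for every \(v\), and glue \(\Sigma_j^+\) in \(T_v\) to \(\Sigma_j^-\) in \(T_{s_jv}\). The result is a Riemannian covering \(M(V)\) of \(X\), connected if \(V\) is. For \(U\subset V\) put \(T_U=\bigcup_{v\in U}T_v\), and write \(f_v\) for the mean of a function \(f\) on \(T_v\). The Poincar\'e and trace inequalities on \(T\) give
\begin{equation}\label{eq:poincare}
 \int_{T_v}|f-f_v|^2\le C\int_{T_v}|\nabla f|^2,\qquad
 |f_v-f_w|^2\le C\int_{T_v\cup T_w}|\nabla f|^2\quad(v\sim w).
\end{equation}
Suppose that \(h>0\) solves \(-\Delta h=\lambda h\) on an open set, with \(0\le\lambda\le1\). If this set contains the interior of the union of \(T_v\) and its neighbours, the elliptic Harnack inequality gives
\begin{equation}\label{eq:harnack}
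 \max_{T_v}h\le C\min_{T_v}h .
\end{equation}
For smooth \(\psi\) compactly supported in the domain of \(h\), integration by parts gives
\begin{equation}\label{eq:ground}
 \int|\nabla\psi|^2-\lambda\int\psi^2=\int h^2|\nabla(\psi/h)|^2 .
\end{equation}

\begin{lemma}\label{lem:lift}
Let \(W\to V\) be a surjection of labelled graphs commuting with each \(s_j\). Let \(\xi:W\to[0,\infty)\) satisfy \(\sum_{w\mapsto v}\xi(w)^2=1\) for all \(v\), and put
\[
 \eta(v)=\sum_{w\mapsto v}\sum_{j,\pm}|\xi(s_j^{\pm1}w)-\xi(w)|^2 .
\]
For every \(\phi\in H^1(M(V))\) there is \(\psi\in H^1(M(W))\) whose square sums to \(\phi^2\) along the fibres and which satisfies
\[
 \int|\nabla\psi|^2\le\int|\nabla\phi|^2+C\sum_v\eta(v)\int_{T_v}\phi^2 .
\]
\end{lemma}

\begin{proof}
Fix disjoint collars of the \(\Sigma_j\) in \(X\), and on each a smooth function \(\theta\) increasing across the collar from \(0\) to \(\pi/2\). Set \(\Xi=\xi(w)\) on \(T_w\) outside the collars. On the collar leading from \(T_w\) to \(T_{s_jw}\), set
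\[
 \Xi=\bigl(\xi(w)^2\cos^2\theta+\xi(s_jw)^2\sin^2\theta\bigr)^{1/2}.
\]
By Cauchy--Schwarz, \((\xi(w)+\xi(s_jw))\sin\theta\cos\theta\le\Xi\). Hence \(|\nabla\Xi|\le C|\xi(s_jw)-\xi(w)|\) on this collar. Let \(\psi\) be \(\Xi\) times the lift of \(\phi\). On each fibre \(\sum\Xi^2=1\) and \(\sum\Xi\nabla\Xi=0\), so \(\sum|\nabla\psi|^2=|\nabla\phi|^2+\phi^2\sum|\nabla\Xi|^2\). Integrate over \(M(V)\).
\end{proof}

\subsection{The tree of lattices and the two groups}

Let \(L\ge5\) be a large odd integer, and put \(N=L^6\) and \(A=L\Z^6\). A \emph{sheet} is a copy of \(\Z^6\) on which \(s_1,\dots,s_6\) are the unit translations. Its \emph{ports} are the points of \(A\). A \emph{bridge} is a path with \(L\) edges. The permutation \(s_7\) exchanges the endpoints of each odd-numbered edge, and \(s_8\) those of each even-numbered edge. Since \(L\) is odd, this labelling reads the same from both ends.

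Begin with one \emph{root} sheet. Join each of its ports by a bridge to the origin of a new sheet, and repeat indefinitely at all unused ports. Let each \(s_j\) fix the vertices where it has not been defined. From now on \(V\) denotes this labelled graph. It looks the same from every port, so its label-preserving automorphisms act transitively on ports. They act freely on \(V\) because \(V\) is connected.

The sheets are the vertices of a tree. Colour them alternately \(1\) and \(2\), giving the root colour \(1\), and let \(\Gamma\) be the group of colour-preserving automorphisms. Then \(\Gamma\backslash V\) consists of two tori \((\Z/L\Z)^6\) joined by one bridge. Put \(X'=M(\Gamma\backslash V)\). Let \(o_1\) be the origin of the root and \(o_2\) the other end of its bridge. The automorphism taking \(o_1\) to \(o_2\) exchanges these two ports and the two colours.

A \emph{marked group} is a quotient of \(\F_2=\langle a,b\rangle\). Given marked groups \(\Lambda_1,\Lambda_2\), set
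\[
 W=V\times\Lambda_1\times\Lambda_2,\qquad M=M(W).
\]
Here \(s_1,\dots,s_8\) act on the first coordinate. Over a sheet of colour \(i\), the permutations \(s_9\) and \(s_{10}\) multiply the \(\Lambda_i\)-coordinate on the right by \(a\) and \(b\). Over inner vertices of bridges they act trivially. The graph \(W\) is connected, and \(M\to X'\) is a normal covering with deck group \(\Gamma\times\Lambda_1\times\Lambda_2\). The observation points \(x,y\in M\) are the copies of one fixed interior point of \(T\) in the tiles indexed by \((o_1,e,e)\) and \((o_2,e,e)\). In each of \(X'\), \(M(V)\) and \(M\), we write \(S_i\) for the union of the tiles of colour \(i\).

\begin{lemma}\label{lem:flat}
In a labelled graph, let \(U=(\Z/L\Z)^6\) be a torus and \(B\) the set of inner vertices of a bridge attached to it. Let \(f\ge0\) be an \(H^1\) function on the interior of \(T_{U\cup B}\) with \(\int f^2\le N\) and \(\int|\nabla f|^2\le K/L\). Put \(\alpha=(N^{-1}\int_{T_U}f^2)^{1/2}\). Then, with \(C\) depending also on \(K\),
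\[
 |f_v-\alpha|\le CL^{-1/2}\quad(v\in U),\qquad
 \int_{T_v}f^2\le C\quad(v\in B).
\]
\end{lemma}

\begin{proof}
Let \(g\) be a function on \(U\) with mean \(\bar g\). Fourier expansion and Cauchy--Schwarz give
\[
 |g(v)-\bar g|^2\le\frac CN\sum_{0<|k|_\infty<L/2}\frac{L^2}{|k|^2}
 \sum_{w\sim w'}|g(w)-g(w')|^2\le C\sum_{w\sim w'}|g(w)-g(w')|^2 .
\]
By \eqref{eq:poincare}, the nonnegative numbers \(f_v\), \(v\in U\), therefore lie in an interval of length \(CL^{-1/2}\). So does their quadratic mean, which is within \(CL^{-1/2}\) of \(\alpha\) by the first inequality in \eqref{eq:poincare}. Along the bridge, the sum of the differences \(|f_v-f_w|\) is at most \(CL^{1/2}(K/L)^{1/2}\). Since \(\alpha\le1\), the means on \(B\) are bounded, and \eqref{eq:poincare} gives the second assertion.
\end{proof}

\subsection{The heat trace and pointwise heat kernels}

Let \(\mathcal F\subset M\) be a relatively compact fundamental domain for \(M\to X'\), and let \(\lambda_0(M)\) be the bottom of the spectrum of \(-\Delta\). The diagonal of the heat kernel of \(M\) descends to \(X'\). Define
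\[
 Z(t)=\int_{X'}p_t(z,z)\,\dd z,\qquad E(t)=-Z'(t)/Z(t).
\]
If \(k(z,z')\ge0\) is invariant under the diagonal action of the deck group, decomposing \(M\) into translates of \(\mathcal F\) shows that
\begin{equation}\label{eq:transport}
 \int_{\mathcal F}\int_M k(z,z')\,\dd z'\,\dd z=\int_{\mathcal F}\int_M k(z',z)\,\dd z'\,\dd z .
\end{equation}
The next lemma holds for every connected normal covering of a closed manifold.

\begin{lemma}\label{lem:trace}
The function \(E(t)\) decreases to \(\lambda_0(M)\) as \(t\to\infty\), and
\begin{equation}\label{eq:trace}
 \int_{X'}\bigl|\nabla\sqrt{p_t(z,z)}\bigr|^2\dd z
 \le\int_{\mathcal F}\int_M|\nabla_zp_{t/2}(z,z')|^2\,\dd z'\,\dd z=-Z'(t).
\end{equation}
\end{lemma}

\begin{proof}
The function \(\psi_z=p_{t/2}(z,\cdot)\) satisfies
\begin{equation}\label{eq:half}
 \|\psi_z\|_2^2=p_t(z,z),\qquad\|\nabla\psi_z\|_2^2=-\partial_tp_t(z,z).
\end{equation}
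Differentiating the first identity in \(z\) and using Cauchy--Schwarz gives the inequality in \eqref{eq:trace}. The equality follows from the second identity and \eqref{eq:transport}.

By \eqref{eq:half}, \(E\ge\lambda_0(M)\). Each \(p_t(z,z)\) is nonincreasing and log-convex in \(t\) by the spectral theorem. Thus \(Z\) is log-convex, and \(E\) decreases to \(\lim(-t^{-1}\log Z(t))\). For \(\phi\in C_c^\infty(M)\) of unit norm, Jensen's inequality and \(p_t(z,z')^2\le p_t(z,z)p_t(z',z')\) give
\[
 e^{-t\|\nabla\phi\|_2^2}\le\langle e^{t\Delta}\phi,\phi\rangle
 \le\int_{\operatorname{supp}\phi}p_t(z,z)\,\dd z\le C_\phi Z(t).
\]
Hence \(\lim E\le\lambda_0(M)\).
\end{proof}

All our coverings have the same lower Ricci bound as \(X\). The parabolic Harnack inequality \cite{LiYau} therefore gives, for \(t\ge1\) and \(z,z'\) in a common tile,
\begin{equation}\label{eq:pointwise}
 p_t(z,z)\le Cp_{t+1}(z,z')\le C^2p_{t+2}(z',z')\le C^2p_t(z',z').
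\end{equation}

\section{Heat kernel comparison for a fixed pair of groups}\label{sec:model}

For a marked group \(\Lambda\), let
\[
 \sigma(\Lambda)=\inf_{\|\xi\|_{\ell^2(\Lambda)}=1}\sum_{g\in\Lambda}
 \bigl(|\xi(ga)-\xi(g)|^2+|\xi(gb)-\xi(g)|^2\bigr)\in[0,4].
\]
The infimum may be taken over \(\xi\ge0\). By Kesten's criterion \cite{Kesten}, it vanishes exactly when \(\Lambda\) is amenable. In the \emph{fixed model}, \(\Lambda_1\) is amenable and \(\sigma=\sigma(\Lambda_2)>0\). Throughout this section \(L\) exceeds a threshold depending only on the tile and its gluing.

\subsection{Ground states concentrated on one sheet}

The stabilizer of the root sheet in \(\Gamma\) is \(A\). The graph \(A\backslash V\) consists of a torus \(U\), one bridge with inner vertices \(B\), a sheet \(U'\) at the far end, and the branches at the other ports of \(U'\).

For \(n\ge0\), take the tiles of all sheets within tree distance \(n\) of the root, together with the inner tiles of all bridges attached to these sheets. Let \(D_n\subset M(V)\) be the interior of their union. The connected open sets \(Y_n=A\backslash D_n\) exhaust \(M(A\backslash V)\), and \(Y_0\) is the interior of \(T_{U\cup B}\). Let \(\mu_n\) be the bottom of the Dirichlet spectrum of \(Y_n\). A test function equal to \(1\) on \(T_U\) and decreasing to zero along the bridge, with gradient at most \(C/L\), gives
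\begin{equation}\label{eq:mu}
 0\le\mu_{n+1}\le\mu_n\le\mu_0\le\frac{C_0}{LN}\le1 .
\end{equation}

\begin{lemma}\label{lem:local}
For every \(n\ge0\) there is a positive eigenfunction \(u_n\in H_0^1(Y_n)\) with eigenvalue \(\mu_n\) such that
\begin{equation}\label{eq:leak}
 \int_{Y_n}u_n^2=N,\qquad\int_{Y_n\setminus T_U}u_n^2\le C_1L^{-3/4}N .
\end{equation}
\end{lemma}

\begin{proof}
A positive eigenfunction with this normalization has energy at most \(C_0/L\). Lemma~\ref{lem:flat} then gives
\begin{equation}\label{eq:bridge}
 \int_{T_v}u_n^2\le C\quad(v\in B).
\end{equation}
This proves the case \(n=0\), since \(Y_0\) is relatively compact.

Let \(n\ge1\). From the previous step we use only that \(u_{n-1}\) exists and that \(\int_{T_U}u_{n-1}^2\ge N/2\). The constants below are thus independent of \(n\), and the induction closes once \(C_1L^{-3/4}\le1/2\).

\smallskip\noindent\emph{A comparison function.}
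Because \(V\) looks the same from every port, \(Y_n\setminus T_U\) is isometric to an open subset of \(D_{n-1}\), with \(U'\) corresponding to the root. Lift \(u_{n-1}\) to \(D_{n-1}\) and transfer it by this isometry. We obtain \(h>0\) on \(Y_n\setminus T_U\) with \(-\Delta h=\mu_{n-1}h\).

Let \(v_*\) be the vertex of \(B\) adjacent to \(U'\). For each port \(q\) of \(U'\) other than the end of this bridge, let \(\Omega_q\) be the component of \(Y_n\setminus T_{U'}\) attached at \(q\). It is a copy of \(Y_{n-1}\setminus T_U\), on which \(h\) is a copy of \(u_{n-1}\). Lemma~\ref{lem:flat} for \(u_{n-1}\), together with \eqref{eq:harnack} and \eqref{eq:mu}, gives
\begin{equation}\label{eq:h}
 c\le h\le C\ \text{ on }T_{U'}\cup T_{v_*},\qquad
 \int_{T_{v_*}}|\nabla h|^2\le\frac{C_0}L,\qquad
 \int_{\Omega_q}h^2\le N .
\end{equation}

\smallskip\noindent\emph{Existence.}
We have \(\mu_n<\mu_{n-1}\). Otherwise the zero extension of \(u_{n-1}\) would minimize the Rayleigh quotient on \(Y_n\). It would then be a nonnegative eigenfunction vanishing on an open set, contrary to the strong maximum principle.

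By \eqref{eq:ground}, the Dirichlet spectrum of \(Y_n\setminus T_U\) lies in \([\mu_{n-1},\infty)\). The essential spectrum of \(Y_n\) lies there too. Indeed, a weakly null Weyl sequence tends to zero locally in \(H^1\), by elliptic regularity and Rellich's theorem, so it can be cut off near the compact set \(T_U\). Hence \(\mu_n\) is an isolated eigenvalue. Since \(Y_n\) is connected, it is simple and has a positive eigenfunction \(u=u_n\), which we normalize by \(\int u^2=N\).

\smallskip\noindent\emph{Two inequalities for \(\omega=u/h\).}
We claim that
\begin{equation}\label{eq:omega}
 \sup_{\Omega_q}\omega\le\max_{T_q}\omega,\qquad
 \int_{T_{U'}}h^2\omega^{-2/3}|\nabla\omega|^2\le C\int_{T_{v_*}}h^2\omega^{1/3}|\nabla\omega| .
\end{equation}
Exhaust \(Y_n\) by smooth connected domains \(O_k\Subset Y_n\). Let \(u^{(k)}\) be their positive Dirichlet ground states, normalized like \(u\) and extended by zero. Their eigenvalues \(\mu^{(k)}\) decrease to the simple isolated eigenvalue \(\mu_n\). Thus \(u^{(k)}\to u\) in \(L^2\), and then in \(C^1\) on compact sets. For large \(k\), the function \(\omega_k=u^{(k)}/h\) satisfies
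\[
 \operatorname{div}(h^2\nabla\omega_k)=(\mu_{n-1}-\mu^{(k)})h^2\omega_k\ge0
 \quad\text{on }O_k\setminus T_U .
\]
The maximum principle on \(\Omega_q\cap O_k\) gives the first claim in the limit.

For the second, choose a smooth cutoff \(0\le\chi\le1\) whose gradient is bounded by \(C\) and supported in \(T_{v_*}\), with \(\chi=0\) on the side of \(U\) and \(\chi=1\) on the side of \(U'\). Testing the differential inequality with \(\chi\cdot((\omega_k+\epsilon)^{1/3}-\epsilon^{1/3})\) gives
\[
 \frac13\int\chi h^2(\omega_k+\epsilon)^{-2/3}|\nabla\omega_k|^2
 \le C\int_{T_{v_*}}h^2\omega_k^{1/3}|\nabla\omega_k| .
\]
Let \(k\to\infty\) and then \(\epsilon\downarrow0\), using Fatou's lemma. This proves \eqref{eq:omega}.

\smallskip\noindent\emph{The mass outside the torus.}
By \eqref{eq:bridge} and \eqref{eq:harnack}, \(u\le C\) on \(T_{v_*}\). We have \(h^2\nabla\omega=h\nabla u-u\nabla h\), and both gradients have \(L^2(T_{v_*})\)-norm at most \(CL^{-1/2}\). It follows from \eqref{eq:h} and \eqref{eq:omega} that \(g=\omega^{2/3}\) satisfies
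\[
 \int_{T_{U'}}|\nabla g|^2\le CL^{-1/2}.
\]
The means \((g_v)_{v\in U'}\) belong to \(\ell^3\), because \(u\in L^2\) and \(h\ge c\) on \(T_{U'}\). Apply \eqref{eq:harnack} to \(u\) and \(h\), then the Sobolev inequality on \(\Z^6\), whose exponent is \(2\cdot6/(6-2)=3\), and then \eqref{eq:poincare}. This gives
\[
 \sum_{v\in U'}\max_{T_v}\omega^2\le C\sum_{v\in U'}g_v^3
 \le C\Bigl(\sum_{v\sim w\text{ in }U'}|g_v-g_w|^2\Bigr)^{3/2}\le CL^{-3/4}.
\]
Adding the contributions of the bridge, the sheet \(U'\) and the branches \(\Omega_q\), we conclude that
\[
 \int_{Y_n\setminus T_U}u^2\le CL+(C+N)\sum_{v\in U'}\max_{T_v}\omega^2\le C_1L^{-3/4}N.\qedhere
\]
\end{proof}

Put \(\lambda_*=\lim\mu_n\). By Lemma~\ref{lem:flat} and \eqref{eq:harnack}, the \(u_n\) lie between positive constants on \(T_U\). Harnack's inequality and interior estimates give a subsequence converging locally to a positive function on \(M(A\backslash V)\). Its lift \(h_*\) to \(M(V)\) solves \(-\Delta h_*=\lambda_*h_*\).

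\subsection{The spectral upper bound from the amenable side}

\begin{lemma}\label{lem:upper}
In the fixed model, \(\lambda_0(M)\le\mu_0\) and \(\lambda_0(M)\le\lambda_*+C\sigma L^{-3/4}\).
\end{lemma}

\begin{proof}
Fix \(n\) and \(\epsilon>0\). For \(v\in V\), define \(q(v)\in A\) by requiring that the vertex of the root sheet nearest to \(v\) lie in \(q(v)+[0,L)^6\). The map \(q\) is \(A\)-equivariant. Its values at adjacent vertices are equal or differ by a standard generator of \(A\). Let \(\zeta\) be the \(\ell^2\)-normalized indicator of a cube in \(A\). Apply Lemma~\ref{lem:lift} to \(V\to A\backslash V\), with \(\xi=\zeta\circ q\) and with \(\phi=N^{-1/2}u_n\) extended by zero. As the cube grows, \(\sup\eta\to0\). We obtain a unit vector in \(L^2(M(V))\) with energy at most \(\mu_n+\epsilon\). The integral \(m\) of its square over \(S_2\) is at most \(C_1L^{-3/4}\), and \(m=0\) if \(n=0\).

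Lift this function along \(W\to V\), using \(\xi(v,g_1,g_2)=\xi_1(g_1)\xi_2(g_2)\), where \(\xi_i\ge0\) nearly attains \(\sigma(\Lambda_i)\). We can arrange that \(\eta\le\epsilon\) on colour \(1\) and \(\eta\le3\sigma\) on colour \(2\), while \(\eta=0\) inside bridges. Hence
\[
 \lambda_0(M)\le\mu_n+C\epsilon+C\sigma m .
\]
Let \(\epsilon\downarrow0\), and either take \(n=0\) or let \(n\to\infty\).
\end{proof}

\subsection{The form lower bound from the nonamenable side}

\begin{lemma}\label{lem:lower}
In the fixed model, every \(\psi\in H^1(M)\) satisfies
\[
 \int_M|\nabla\psi|^2\ge\lambda_*\int_M\psi^2+c\sigma\int_{S_2}\psi^2 .
\]
\end{lemma}

\begin{proof}
By density we may take \(\psi\in C_c^\infty(M)\). Lift \(h_*\) to \(M\) and set \(f=\psi/h_*\). For \(v\in V\) of colour \(2\), let \(\widetilde T_v\subset M\) be the preimage of \(T_v\). Apply the definition of \(\sigma\) to \(g_2\mapsto f_{(v,g_1,g_2)}\) and sum over \(g_1\). Together with \eqref{eq:poincare} and \(\sigma\le4\), this gives
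\[
 \sigma\int_{\widetilde T_v}f^2\le C\int_{\widetilde T_v}|\nabla f|^2 .
\]
The values of \(h_*\) on \(\widetilde T_v\) are its values on \(T_v\). By \eqref{eq:harnack} we may therefore insert the weight \(h_*^2\) in both integrals. Sum over \(v\) and use \eqref{eq:ground}.
\end{proof}

\subsection{Comparison across a bridge}

\begin{proposition}\label{prop:model}
In the fixed model,
\[
 \limsup_{t\to\infty}\frac{p_t(y,y)}{p_t(x,x)}\le C_2L^{-3/4},
\]
where \(C_2\) does not depend on \(L\), \(\Lambda_1\) or \(\Lambda_2\).
\end{proposition}

\begin{proof}
On \(X'\) put \(f(z)=(Np_t(z,z)/Z(t))^{1/2}\) and \(\alpha_i=(N^{-1}\int_{S_i}f^2)^{1/2}\). Apply Lemma~\ref{lem:lower} to \(p_{t/2}(z,\cdot)\), integrate over \(z\in\mathcal F\), and divide by \(Z(t)\). By \eqref{eq:half} and \eqref{eq:transport},
\[
 c\sigma\alpha_2^2\le E(t)-\lambda_* .
\]
By Lemmas~\ref{lem:trace} and~\ref{lem:upper}, the right side has limit at most \(C\sigma L^{-3/4}\). Dividing by \(\sigma>0\), we find that \(\alpha_2^2\le CL^{-3/4}\) for all large \(t\).

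The same two lemmas and \eqref{eq:mu} give \(\int_{X'}|\nabla f|^2\le NE(t)\le2C_0/L\) for large \(t\). Also \(\int_{X'}f^2=N\). Lemma~\ref{lem:flat} thus applies to both tori of \(\Gamma\backslash V\). Its bound on the bridge gives \(\alpha_1^2\ge1-\alpha_2^2-CL/N\). Its bound on the tori gives
\[
 f_{o_1}\ge\alpha_1-CL^{-1/2}\ge\tfrac12,\qquad
 f_{o_2}\le\alpha_2+CL^{-1/2}\le CL^{-3/8}.
\]
By \eqref{eq:pointwise}, \(f\) is comparable to its mean on each tile. Therefore \(p_t(y,y)/p_t(x,x)\le C(f_{o_2}/f_{o_1})^2\le C_2L^{-3/4}\) for large \(t\).
\end{proof}

\section{Stability under changes of long relations}\label{sec:stability}

Two marked groups are \emph{\(\rho\)-close} if the same words of length at most \(\rho\) are trivial in both. This is an equivalence relation, and we apply it to pairs coordinate by coordinate.

\begin{lemma}\label{lem:stable}
Given \(t,\epsilon>0\), there is \(\rho\) such that the heat kernels associated with any two \(\rho\)-close pairs satisfy \(|p_t(z,z)-\widetilde p_t(z,z)|\le\epsilon\) for \(z\in\{x,y\}\).
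\end{lemma}

\begin{proof}
View a labelled graph as a set with a right action of \(\F_{10}\). Let \(\widehat p_t\) be the heat kernel of \(M(\F_{10})\), and let \(z_g\) be the copy of the chosen point of \(T\) in the tile indexed by \(g\). If \(z\) lies in the tile \(w=(o_i,e,e)\), the formula for heat kernels under coverings reads
\[
 p_t(z,z)=\sum_{g\in\F_{10}:\,wg=w}\widehat p_t(z_e,z_g).
\]
Following a word \(g\) from \(w\) writes a word of length at most \(|g|\) in each group coordinate, and these two words do not depend on the groups. For \(|g|\le\rho\), the condition \(wg=w\) is thus the same for both pairs. The difference of the kernels is at most \(\sum_{|g|>\rho}\widehat p_t(z_e,z_g)\). This tends to zero, because the sum over all \(g\) is a value of the heat kernel of \(X\).
\end{proof}

Mark \(\Z\wr\Z\) by taking \(a\) to be the shift and \(b\) the generator of the lamp at \(0\). Let \(\mathcal C\) be the class of residually solvable marked groups that map onto \(\Z\wr\Z\) compatibly with the markings. It contains \(\Z\wr\Z\).

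\begin{lemma}\label{lem:groups}
For every \(\Lambda\in\mathcal C\) and every \(\rho\), the class \(\mathcal C\) contains both an amenable group and a nonamenable group that are \(\rho\)-close to \(\Lambda\).
\end{lemma}

\begin{proof}
The derived subgroups \(\Lambda^{(j)}\) have trivial intersection, so the solvable group \(\Lambda/\Lambda^{(j)}\) is \(\rho\)-close to \(\Lambda\) for large \(j\). For \(j\ge2\) it still maps onto the metabelian group \(\Z\wr\Z\). This is the amenable example.

Next fix an integer \(k>2\rho\). In \(\F_2\wr\Z\), let \(a\) be the shift. Let \(b_k\) be the configuration carrying one free generator at \(0\), the other at \(k\), and the identity elsewhere. Put \(H=\langle a,b_k\rangle\). The \(k\)-th coordinates of \(b_k\) and \(a^kb_ka^{-k}\) form a basis of \(\F_2\), so \(H\) is nonamenable. It is residually solvable, since the quotients \((\F_2/\F_2^{(j)})\wr\Z\) separate its elements.

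A word of length at most \(\rho\) is a product of conjugates \(a^ib^{\pm1}a^{-i}\) with \(|i|\le\rho\), followed by a power of \(a\). In \(H\), the conjugates with distinct \(i\) have disjoint supports \(\{i,i+k\}\) and infinite order. Hence \(H\) is \(\rho\)-close to \(\Z\wr\Z\).

Let \(\Lambda'\le\Lambda\times H\) be generated by \((a,a)\) and \((b,b_k)\). It is residually solvable and maps onto both factors, so it is a nonamenable member of \(\mathcal C\). A word of length at most \(\rho\) that is trivial in \(\Lambda\) is trivial in \(\Z\wr\Z\), hence in \(H\), hence in \(\Lambda'\). The converse follows by projecting to \(\Lambda\).
\end{proof}

\section{Construction of the periodic counterexample}\label{sec:construction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix \(L\) so large that Section~\ref{sec:model} applies and \(C_2L^{-3/4}<1/R\). We choose pairs \((\Lambda_{1,n},\Lambda_{2,n})\) in \(\mathcal C\). For odd \(n\), only the first group is amenable, and we put \((x_n,y_n)=(x,y)\). For even \(n\), only the second is amenable, and we put \((x_n,y_n)=(y,x)\). Lemma~\ref{lem:groups} supplies the first pair.

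Suppose that the \(n\)-th pair has been chosen. Apply Proposition~\ref{prop:model}, after exchanging the colours if \(n\) is even. There is a time \(t_n\ge n\) at which the heat kernel of this pair satisfies
\begin{equation}\label{eq:stage}
 R\,p_{t_n}(y_n,y_n)<p_{t_n}(x_n,x_n).
\end{equation}
By Lemma~\ref{lem:stable}, there is an integer \(\rho_n\), larger than all earlier ones, such that \eqref{eq:stage} holds for every \(\rho_n\)-close pair. Use Lemma~\ref{lem:groups} to choose the next pair \(\rho_n\)-close to this one, with the roles reversed.

For each \(i\), a given word is either trivial in \(\Lambda_{i,n}\) for all large \(n\) or nontrivial for all large \(n\). The words of the first kind form a normal subgroup of \(\F_2\). Let \(\Lambda_i\) be the quotient. The pair \((\Lambda_1,\Lambda_2)\) is \(\rho_n\)-close to the \(n\)-th pair for every \(n\). Its covering \(M\) therefore satisfies all the inequalities \eqref{eq:stage}, and \eqref{eq:target} follows.

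Both \(\Lambda_i\) map onto \(\Z\wr\Z\). The deck group \((\Gamma\times\Lambda_1)\times\Lambda_2\) is thus a direct product of two infinite finitely generated groups, so it has one end. It acts properly and cocompactly on \(M\), so \(M\) has one end as well.
\end{proof}

\begin{corollary}\label{cor:hyp}
In every dimension \(d\ge2\), some closed hyperbolic manifold has a one-ended normal covering without the strong ratio limit property.
\end{corollary}

\begin{proof}
Closed hyperbolic manifolds with large fundamental group exist in every dimension \(d\ge2\), by Lubotzky \cite{Lubotzky}. Apply Theorem~\ref{thm:main}.
\end{proof}

In low dimensions the hypothesis of Theorem~\ref{thm:main} cannot be weakened. The positive half of the next statement is the heat kernel analogue of Avez's theorem.

\begin{corollary}\label{cor:low}
Let \(X\) be a closed connected Riemannian manifold of dimension two or three. All periodic coverings of \(X\) have the strong ratio limit property if and only if \(\pi_1(X)\) is virtually solvable.
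\end{corollary}

\begin{proof}
In these dimensions \(\pi_1(X)\) is either virtually solvable or large. For surfaces this follows from their classification. For three-manifolds it is a consequence of geometrization and Agol's theorem \cite{Agol}; see \cite{AFW}. Theorem~\ref{thm:main} covers the large case.

In the other case, a periodic covering is a normal covering \(M\to X'\) of a closed manifold with amenable deck group. Then \(\lambda_0(M)=0\) by \cite{Brooks,BMP}, so \(E(t)\to0\). Let constants now depend on \(M\to X'\), and put \(k_t=p_t/Z(t)\). The Harnack argument in \eqref{eq:pointwise} gives \(p_t(z,z)\le CZ(t)\) for \(t\ge1\), and hence \(k_t\le C\). For \(t\ge2\) we have \(Z(t-1)\le e^{E(1)}Z(t)\), so interior parabolic estimates make these \(k_t\) equicontinuous. The semigroup identity, Cauchy--Schwarz and \eqref{eq:trace} give
\[
 \int_{\mathcal F}|\nabla_zk_t(z,z')|^2\,\dd z\le E(t)\,k_t(z',z')\longrightarrow0,
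\]
and the same holds on each translate of \(\mathcal F\). Every locally uniform subsequential limit of \(k_t\) is therefore constant in \(z\), and by symmetry in \(z'\). Integration along the diagonal identifies the constant as \(1/\vol X'\). Thus \(p_t(z,z')/p_t(o,o)\to1\).
\end{proof}

\section{Construction of the Cayley graph}\label{sec:cayley}

On a group, an explicit harmonic function replaces Lemma~\ref{lem:local}. This section uses only Lemma~\ref{lem:groups} and the limiting procedure above, and its notation is independent of the earlier sections.

\begin{proof}[Proof of Theorem~\ref{thm:cayley}]
Let \(\nu\) be the uniform measure on \(K=\{-L,\dots,L\}^6\setminus\{0\}\), and put
\[
 \mathcal G=\sum_{n\ge0}\nu^{*n},\qquad F=\frac{\mathcal G}{\mathcal G(0)},\qquad
 \beta=\sum_z\nu(z)F(z),\qquad\kappa=\sum_{z\ne0}F(z)^2 .
\]
Then \(F>0\), \(F(0)=1\), and \(F\) is \(\nu\)-harmonic away from \(0\). By Plancherel's theorem,
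\[
 \kappa\le(2\pi)^{-6}\int_{[-\pi,\pi]^6}\frac{\widehat\nu(\theta)^2}{(1-\widehat\nu(\theta))^2}\,\dd\theta .
\]
Pairing consecutive terms gives \(|(2L+1)^{-1}\sum_{|j|\le L}e^{ijs}|\le\frac13+\frac23\cos(s/2)\) for \(|s|\le\pi\). Removing the origin from the cube only increases \(1-\widehat\nu\), so \(1-\widehat\nu(\theta)\ge c|\theta|^2\) with an absolute constant \(c\). Moreover \(\widehat\nu(\theta)\to0\) as \(L\to\infty\) for \(\theta\ne0\). Since \(|\theta|^{-4}\) is locally integrable, \(\kappa\to0\). Fix \(L\) with \(8\sqrt\kappa<\min\{\varepsilon,1\}\).

Let \(\Gamma=A_1*A_2\) with \(A_i=\Z^6\). Let \(K_i\subset A_i\) be the copy of \(K\), and let \(P_i\) average over right multiplication by \(K_i\). Write \(\gamma\in\Gamma\) uniquely as \(z_0z_1\cdots z_m\), where \(z_0\in A_1\) may be trivial and \(z_1,z_2,\dots\) are nontrivial and lie alternately in \(A_2,A_1,\dots\). Define
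\[
 h(\gamma)=F(z_1)\cdots F(z_m),
\]
so that \(h=1\) on \(A_1\). At \(\gamma\), the operator belonging to the factor of \(z_m\) preserves \(h\), and the other operator multiplies it by \(\beta\). Thus \((P_1+P_2)h=r_*h\) with \(r_*=1+\beta\). The Schur test gives \(\|P_1+P_2\|\le r_*\) on \(\ell^2(\Gamma)\).

The sum of \(h^2\) over the elements with a given \(z_0\) is \(1/(1-\kappa)\). Let \(\phi_k\) be the \(\ell^2\)-normalized restriction of \(h\) to \(\{|z_0|_\infty\le k\}\). The function \((P_1+P_2-r_*)\phi_k\) is supported on \(O(k^5)\) points of \(A_1\) and has size \(O(k^{-3})\), so it tends to zero in \(\ell^2\). The part of \(\phi_k\) outside \(A_1\) has norm \(\sqrt\kappa\), and \(P_2\) has no transitions within \(A_1\). Hence
\begin{equation}\label{eq:phi}
 \langle(P_1+P_2)\phi_k,\phi_k\rangle\to r_*,\qquad
 \langle P_2\phi_k,\phi_k\rangle\le2\sqrt\kappa .
\end{equation}

For marked groups \(\Lambda_1,\Lambda_2\) mapping onto the marked group \(\Z\wr\Z\), set
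\[
 G=\Gamma\times\Lambda_1\times\Lambda_2,\qquad
 S_i=K_i\times\{e,a^{\pm1},b^{\pm1}\}\subset\Gamma\times\Lambda_i\le G,\qquad S=S_1\cup S_2 .
\]
The sets \(S_1,S_2\) are symmetric, disjoint and of equal size, and together they generate \(G\). Let \(J_i\) average over \(\{e,a^{\pm1},b^{\pm1}\}\) on \(\ell^2(\Lambda_i)\). Averaging over \(S_i\) is the operator \(Q_i=P_i\otimes J_i\), and the lazy walk has transition operator \(P=\frac12I+\frac14(Q_1+Q_2)\ge0\). With \(\psi_n=P^n\delta_e/\|P^n\delta_e\|_2\), put
\[
 m_i(n)=\langle Q_i\psi_n,\psi_n\rangle=\frac1{|S_i|}\sum_{g\in S_i}\frac{P^{2n}(e,g)}{P^{2n}(e,e)} .
\]
By translation invariance, the spectral measure of \(P\) at \(\delta_e\) has the whole spectrum as its support. Since \(P\ge0\), it follows that \(m_1(n)+m_2(n)\) tends to the top \(r\) of the spectrum of \(Q_1+Q_2\).

Suppose that only \(\Lambda_1\) is amenable. By Kesten's criterion, \(\|J_1\|=1\) and \(\tau=\|J_2\|\in(0,1)\). These norms are the tops of the spectra, because the kernels are nonnegative. Testing on products of \(\phi_k\) with approximate top eigenvectors of \(J_1\) and \(J_2\), and using \eqref{eq:phi}, gives
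\[
 r\ge r_*-2(1-\tau)\sqrt\kappa .
\]
On the other hand, put \(\bar\psi_n(\gamma)=\|\psi_n(\gamma,\cdot)\|_2\). Then \(m_i(n)\le\|J_i\|\langle P_i\bar\psi_n,\bar\psi_n\rangle\), so \(m_1+m_2/\tau\le r_*\). Consequently \((1/\tau-1)\limsup m_2\le r_*-r\). The factor \(1-\tau\) cancels, and we obtain
\[
 \limsup_{n\to\infty}m_2(n)\le2\sqrt\kappa,\qquad
 \liminf_{n\to\infty}m_1(n)\ge1-4\sqrt\kappa .
\]
If only \(\Lambda_2\) is amenable, the same bounds hold with the indices exchanged.

The numbers \(m_i(n)\) depend only on the relations of length at most \(2n+1\) in the two groups. We can therefore repeat the construction of Section~\ref{sec:construction}. At odd stages choose a time with \(m_1>1-5\sqrt\kappa\), and at even stages one with \(m_1<3\sqrt\kappa\). For the limiting pair, \(\limsup m_1-\liminf m_1\ge1-\varepsilon\). Since \(m_1\) is an average over \(S_1\), the quotient for some \(g\in S_1\) oscillates by at least this amount. Each quotient lies in \([0,1]\), because \(P^n\) is positive semidefinite with constant diagonal. This gives both inequalities of the theorem.
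\end{proof}

\end{document}
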